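\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\G{\mathcal G}
\def\cS{\mathcal S}
\def\SU{\mathrm{SU}}
\def\SO{\mathrm{SO}}
\def\U{\mathrm{U}}
\def\d{\mathrm d}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\th{\theta}
\def\ka{\kappa}
\def\si{\sigma}
\def\om{\omega}
\def\vp{\varphi}
\def\La{\Lambda}
\def\Ga{\Gamma}
\def\Th{\Theta}
\def\De{\Delta}
\def\na{\nabla}
\def\supp{\mathop{\rm supp}}
\title{Limits of nonsingular special Lagrangian $m$-folds in $\C^m$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

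Which singular special Lagrangian $m$-folds are limits of nonsingular ones? This question lies behind the examples of Joyce \cite{Joyc1}, because both the SYZ conjecture and the proposed invariants counting special Lagrangian 3-folds depend on how such submanifolds degenerate. The answer is known for only a few singularities, and Haskins and Pacini \cite{HaPa} showed that some special Lagrangian cones cannot be smoothed at all.

In this paper we answer the question completely, in convex domains of $\C^m$ for $m\ge3$, when one is allowed to divide by a large multiplicity. The main result, Theorem \ref{main}, says that {\it every closed positive special Lagrangian current is a limit of currents $[L_k]/N_k$, where the $L_k$ are nonsingular immersed special Lagrangian $m$-folds and the $N_k$ are integers}. When $m=3$ the $L_k$ are embedded. Nothing is assumed about the singularities of the current, and it need not be rectifiable. The limiting distribution of tangent planes can be prescribed as well.

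We set up notation and state the theorem in \S\ref{s2}. The proof builds Lagrangians whose Lagrangian angle $\th$ is smaller and smaller. In \S\ref{s3} a duality argument gives Lagrangians approximating the current on which $\th$ is small outside a set of small volume. Section \ref{s4} develops the basic operation: one gathers $\th$ into small bumps, and removes each bump by attaching a Lawlor neck to an auxiliary plane. To keep the added volume small, each auxiliary plane is shared between many translates of the Lagrangian.

In \S\ref{s5} this operation makes $\th$ uniformly small. That is not enough for the Implicit Function Theorem, as the curvature is by then very large. So in \S\ref{s6} we iterate a sharper version, which decreases $\th$ much faster than it increases the curvature. After finitely many steps the equation can be solved exactly, which we do in \S\ref{s7}. Section \ref{s8} gives examples, and says what the theorem leaves open.

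When $m=2$, special Lagrangian surfaces are holomorphic curves, and the statement for currents is the approximation of closed positive $(1,1)$-currents by divisors, due to Lelong and Demailly \cite{Dema}. That proof uses holomorphic functions, for which there is no substitute when $m\ge3$. Demailly's conjectured extension to higher codimension, on projective manifolds, was disproved by Babaee and Huh \cite{BaHu}. Positive currents for general calibrations were studied by Harvey and Lawson \cite{HaLa1,HaLa2}.

The closest earlier constructions are the gluing theorems of Butscher \cite{Buts}, Lee \cite{Lee} and Joyce \cite{Joyc2}, and the bridge principle of Dimler and Gaia \cite{DiGa}. These start from a fixed configuration with isolated singularities which is already special Lagrangian. Our Lemma \ref{glue} is a local version of the gluing theorems. The idea of treating many small necks as point charges which imitate a continuous source comes from Cioranescu and Murat \cite{CiMu}, and from Kapouleas' doubling constructions \cite{Kapo}. The duality argument in \S\ref{s3} is in the spirit of Kinderlehrer and Pedregal's description of gradient Young measures \cite{KiPe}.

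\section{Special Lagrangian submanifolds and varifolds in $\C^m$}
\label{s2}

Throughout $m\ge3$, and $\C^m$ has its usual complex structure $J$, K\"ahler form $\om$ and holomorphic volume form $\Omega$. Write $\G$ for the compact connected manifold of oriented Lagrangian planes. Each $P\in\G$ has $\Omega|_P=e^{i\th}{\rm vol}_P$ for some $\th$. Let $\cS\subset\G$ be the set of {\it special Lagrangian}, or {\it SL}, planes, those with $e^{i\th}=1$.

\begin{dfn}
By a {\it Lagrangian} we mean a smooth proper Lagrangian immersion $\iota:\La\to\C^m$ of an oriented $m$-manifold, which may be disconnected, together with a smooth {\it angle} $\th:\La\to\R$ such that $\iota^*\Omega=e^{i\th}{\rm vol}$. Its mean curvature is $J\na\th$, and it is SL where $\th=0$. The part of $\La$ {\it over} $W\subset\C^m$ is $\iota^{-1}(W)$. The {\it Gauss measure} $|\La|$ is the image of the volume measure under $p\mapsto(\iota(p),T_p\La)\in\C^m\times\G$.

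A {\it weighted Lagrangian} is a pair $(\La,N)$ with $N$ a positive integer. The {\it weighted volume} of a subset of $\La$ is its volume divided by $N$.
\end{dfn}

\begin{dfn}
An {\it SL varifold} on an open set $U\subset\C^m$ is a positive Radon measure $\mu$ on $U\times\cS$. It defines an $m$-current by $T_\mu(\eta)=\int\eta_z(\vec P)\,\d\mu(z,P)$, where $\vec P$ is the unit $m$-vector of $P$. Such currents are called {\it positive SL currents}. We call $\mu$ {\it closed} if $\partial T_\mu=0$ in $U$.
\end{dfn}

Any limit of multiples of Gauss measures of SL $m$-folds without boundary is closed, by Stokes' Theorem. Our main result is the converse.

\begin{thm}
\label{main}
Let $m\ge3$, let $U\subset\C^m$ be open and convex, let $\mu$ be a closed SL varifold on $U$, and let $W\Subset U$ be open. Then there are nonsingular SL $m$-folds $L_k$, properly immersed in $W$, and positive integers $N_k$, such that $|L_k|/N_k\to\mu$ weakly as measures on $W\times\cS$. If $m=3$, the $L_k$ may be taken to be embedded.
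\end{thm}

\begin{cor}
Every closed positive SL current $T$ on $U$ is the weak limit on $W$ of currents $[L_k]/N_k$, with $L_k$ as above. In particular this holds for every SL integral cycle, and for every SL cone.
\end{cor}

For $W$ open and bounded, put $W_s=\{z\in W:{\rm dist}(z,\partial W)>s\}$. For measures $\mu,\mu'$ on $\C^m\times\G$, let $d_W(\mu,\mu')$ be the supremum of $\int\vp\,\d(\mu-\mu')$ over 1-Lipschitz functions $\vp$ supported in $W\times\G$ with $|\vp|\le1$. It is enough to approximate $\mu$ in this distance.

\subsection{Some formulae}

If $V$ is a function on a Lagrangian plane $P$ with angle $\th_P$, then the {\it graph of} $\na V$, the set of points $x+J\na V(x)$, is Lagrangian with angle
\begin{equation}
\label{graph}
\th=\th_P+F(\na^2V),\qquad F(A)={\rm tr}\arctan A={\rm tr}A+O(|A|^3).
\end{equation}
If $\ga$ is an immersed curve in $\C\setminus\{0\}$, then $\{\ga(s)x:x\in S^{m-1}\subset\R^m\}$ is Lagrangian with angle
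\begin{equation}
\label{radial}
\th=(m-1)\arg\ga+\arg\ga'.
\end{equation}
This is the ansatz of \cite[\S6.2]{Joyc1}. If $\ga$ runs into 0 along a ray, the Lagrangian closes up smoothly with a flat disc.

On a minimal $m$-fold we have $\De|z|^2=2m$ and $|\na|z|^2|\le2|z|$. Hence for $s>0$,
\begin{equation}
\label{barrier}
\De(\ep^2+|z|^2)^{-s}\le-2s(m-2-2s)(\ep^2+|z|^2)^{-s-1}.
\end{equation}

Let $\Ga$ be the decaying solution of $\De\Ga=\de_0$ on $\R^m$. Fix a radial cutoff $\chi$, equal to 1 on the ball $B_1$ and supported in $B_2$, and define $\be$ by $\De(\chi\Ga)=\de_0-\be$. Then $\be$ is smooth, is supported in $1\le|x|\le2$, and has integral 1. Put $\be_\ell(x)=\ell^{-m}\be(x/\ell)$.

\subsection{Lawlor necks}

The following examples are due to Lawlor \cite{Lawl}; see also \cite[\S6]{Joyc2}.

\begin{thm}
\label{lawlor}
Let $\phi_1,\ldots,\phi_m\in(0,\pi)$ have sum $\pi$. Then there is an embedded SL $m$-fold $\mathcal N\cong S^{m-1}\times\R$, depending smoothly on the $\phi_j$, asymptotic to the planes $\R^m$ and ${\rm diag}(e^{i\phi_j})\R^m$. After dilating $\mathcal N$ and labelling the planes $P_+,P_-$ suitably, its ends are the graphs of $\na f_\pm$ over $P_\pm$, where $f_\pm=\pm\Ga+O(|x|^{1-m})$, with the corresponding bounds on derivatives.
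\end{thm}

We call $(P_+,P_-)$, with their SL orientations, and its images under $\SU(m)$, {\it Lawlor pairs}. They form an open subset of $\cS\times\cS$. Fix one $\SU(m)$-orbit of Lawlor pairs, and call these {\it standard}. Each $P\in\cS$ is the first member of a standard pair, and the second member of another. When $m=3$, any two transverse SL planes form a Lawlor pair in some order.

\subsection{Flatness at a given scale}

For a function or tensor $f$ on $B_r\subset\R^m$, let $\|f\|_r$ be the $C^{10,1/2}$ norm of $x\mapsto f(rx)$ on $B_1$.

\begin{dfn}
We say $\La$ is {\it $(r,b)$-flat} at $p$ if a neighbourhood of $p$ is mapped diffeomorphically to the graph of $\na V$ over $B_r\subset T_p\La$, centred at $\iota(p)$, with $\|\na^2V\|_r\le b$. This gives coordinates $x$ near $p$. For $\rho\le r$ we write $D(p,\rho)$ for the disc $|x|<\rho$. Norms $\|f\|_\rho$ of functions on $\La$ are taken in these coordinates.
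\end{dfn}

As $\na^2V(0)=0$, an $(r,b)$-flat point is also $(\rho,Cb\rho/r)$-flat. Here and below $C$ denotes a constant which may change from line to line. Distances between points of $\La$ are always intrinsic. In particular, other sheets of $\La$ passing near $\iota(p)$ have no effect on flatness at $p$.

\section{Lagrangians which are nearly special on most of their volume}
\label{s3}

We begin with two surgeries which cost very little volume.

\begin{lem}
\label{hairpin}
Let $\Th\ge4$ and $0<t<\frac1{10}$. Consider discs with $|\th|\le\Th$ which are graphs of gradients over the unit ball of a Lagrangian plane $P$, and which are close enough in $C^1$ to that ball.
\begin{itemize}
\item[{\rm(a)}] Given two such discs with opposite orientations, we can delete their parts over $B_{1-3t}$ and join the remaining annuli to each other.
\item[{\rm(b)}] Given one such disc, we can replace its part over $B_{1-3t}$ by the flat disc with the same orientation and with angle in $[-\pi,\pi]$.
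\end{itemize}
In both cases the result is a Lagrangian which is unchanged near the boundary, and the transition region has $|\th|\le\Th+1$ and volume at most $Ct$, where $C$ depends only on $m$ and $\Th$.
\end{lem}

\begin{proof}
Cutting off the potentials, we may suppose that the discs lie in $P=\R^m$ over $B_{1-t}$. Now use \eqref{radial}. In (a) the two angles differ by an odd multiple of $\pi$. Let $\ga$ travel inwards along the real axis, turn through this multiple of $\pi$ near the point $1-2t$, and return along the real axis. In (b), let $\ga$ make the required number of small full loops near $1-2t$ and continue to 0. By making the turns thin and small, we keep $\arg\ga$ close to 0, keep $\arg\ga'$ close to the interval between its end values, and keep the length of the transition at most $Ct$.
\end{proof}

A curve which leaves 0 along the real axis, turns through $\pi$ and returns to 0 gives an immersed Lagrangian sphere. So any flat Lagrangian disc lies in a compact Lagrangian.

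The next lemma is the only place where we use that $\mu$ is closed.

\begin{lem}
\label{null}
Let $\vp$ be a continuous, compactly supported function on $U\times\G$, with $\int\vp\,\d|\La|=0$ for every compact Lagrangian $\La$. Then $\int\vp\,\d\mu=0$ for every closed SL varifold $\mu$ on $U$.
\end{lem}

\begin{proof}
Shrinking $\La$ to a point $z$ shows that $\vp(z,\cdot)$ has integral zero over every compact Lagrangian. Fix $P\in\G$. For a symmetric matrix $A$, let $w(A)$ be the value of $\vp(z,\cdot)$ on the graph of $A$ over $P$, multiplied by $\det(1+A^2)^{1/2}$. Perturbing a flat disc in a compact Lagrangian gives
\[
\int\bigl(w(A+\na^2u)-w(A)\bigr)\d x=0\qquad\text{for all }u\in C^\infty_c(P).
\]
By Ball, Currie and Olver \cite[Th.~3.4, Th.~4.1]{BCO}, a continuous function with this property is an affine combination of the minors of $A$. Thus $\vp(z,\cdot)$ is locally the restriction to $\G$ of an $m$-form. As $\G$ is connected and real analytic, this holds globally. So $\vp(z,P)=\eta_z(\vec P)$ for a continuous, compactly supported $m$-form $\eta$ on $U$. Mollifying by translations, we may suppose $\eta$ is smooth.

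Since $\om\wedge:\La^{m-1}\to\La^{m+1}$ is an isomorphism, $\d\eta=\om\wedge\zeta$ for a unique $\zeta$. Deform a flat disc $D$ in a compact Lagrangian using a Hamiltonian $h$ which vanishes near $\partial D$. This gives $\int_D\d h\wedge\zeta=0$, and so $\d\zeta$ vanishes on every Lagrangian plane. Also $\om\wedge\d\zeta=0$, so $\d\zeta$ is primitive. Lagrangian $m$-vectors span the primitive $m$-vectors, and hence $\d\zeta=0$.

Now $U$ has no compactly supported cohomology in degrees $m-1$ and $m$. Therefore $\zeta=\d\xi$ and $\eta-\om\wedge\xi=\d\xi'$, with $\xi,\xi'$ compactly supported in $U$. As $T_\mu$ is closed and Lagrangian, $T_\mu(\eta)=0$.
\end{proof}

The operator $\eta\mapsto\d\zeta$ used here is the symplectic form of Rumin's operator \cite{Rumi}.

\begin{prop}
\label{stage0}
Let $\mu$ be a closed SL varifold on $U$, let $W\Subset W'\Subset U$ be open, and put $M=\mu(W'\times\cS)+1$. Let $\tau,e>0$. Then there is $\Th$ such that for every $t>0$ there exists a weighted Lagrangian $(\La,N)$ with $d_W(|\La|/N,\mu)\le e$, and with the following properties over $W$:
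\begin{itemize}
\item[{\rm(i)}] $|\th|\le\Th$, and the weighted volume is at most $M$;
\item[{\rm(ii)}] the set where $|\th|>\tau$ has weighted volume at most $e$;
\item[{\rm(iii)}] the set where $|\th|>4$ has weighted volume at most $t$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Q\subset W'$ be a compact neighbourhood of $\overline W$. The group $\U(m)\ltimes\C^m$ acts transitively on $\C^m\times\G$. Let $\ka$ be a smooth probability density on this group, supported so near the identity that, over $Q$, the average $\ka*\mu$ depends only on $\mu$ over $W'$, is supported on planes with $|\th|<\min(\tau,1)/2$, and satisfies $d_W(\ka*\mu,\mu)<e/2$. Averaging by $\ka$ turns measures into smooth densities.

A measure on $Q\times\G$ which annihilates $\ka*|\La|$ for all compact $\La$ also annihilates $\ka*\mu$, by Lemma \ref{null}. So by the Hahn--Banach Theorem, for any $e'>0$ there are compact Lagrangians $\La_1,\ldots,\La_n$ and real numbers $c_i$ such that $\sum c_i\,\ka*|\La_i|$ is uniformly within $e'$ of $\ka*\mu$ on $Q\times\G$. Let $\La_i'$ be $\La_i$ if $c_i\ge0$, and otherwise $\La_i$ with its orientation reversed and $\pi$ added to its angle. Put $\rho=\sum|c_i|\,\ka*|\La_i'|$. Write a bar for reversal of orientation on $\G$. As $\ka*\mu$ and its reverse have disjoint supports,
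\begin{equation}
\label{net}
(\rho-\bar\rho)_+=\ka*\mu+O(e')\quad\text{on }Q\times\G.
\end{equation}
Fix $e'$ much smaller than $\min(e,1)$, and fix $\Th\ge5$ so that the $\La'_i$ and their images under $\supp\ka$ have $|\th|\le\Th-1$.

Let $t'>0$. Choose finitely many disjoint balls in the unit cube of $\R^m$, with radii $a_l$, which fill all but a fraction $t'$ of it. For small $s$, repeat this pattern at scale $s$ in nearly isometric charts on each $\La_i'$. This gives disjoint discs of radii $sa_l$ which fill all but a fraction $2t'$ of $\La_i'$. For each $l$, the counting measure of their centres and tangent planes, multiplied by $s^m$, tends weakly to $|\La_i'|$ as $s\to0$. After averaging by $\ka$ the convergence is uniform.

Now let $\La$ be the union over $i$ of $\lfloor N|c_i|\rfloor$ images of $\La_i'$, under group elements chosen independently with law $\ka$. Partition $Q\times\G$ into cells of diameter much less than $s$, which are interchanged in pairs by reversal. For each $l$ and each pair of cells, pair off as many discs of type $l$ as possible, one from each cell. By the law of large numbers, when $N$ is large the unpaired discs of each type are distributed according to $Ns^{-m}\bigl((\rho-\bar\rho)_++o(1)\bigr)$.

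After rescaling to unit radius, paired discs are arbitrarily close in $C^1$ to one flat disc. Apply Lemma \ref{hairpin}(a) to each pair and Lemma \ref{hairpin}(b) to each unpaired disc, with parameter $t'$. Over $W$, what remains consists of flat discs with angles in $[-\pi,\pi]$, distributed according to \eqref{net} up to errors $O(t')+o(1)$, and of a set of weighted volume $O(t')$ on which $|\th|\le\Th$. The constants in $O(t')$ depend on the $\La_i$ and $c_i$, which are now fixed. Taking $t'$ and then $s$ small proves the proposition.
\end{proof}

\section{Changing the angle by attaching necks}
\label{s4}

\subsection{Gathering the angle into bumps}

Functions with vanishing moments can be subtracted from $\th$ by a local deformation, with a small error.

\begin{lem}
\label{move}
Given an integer $\nu\ge1$ and $C_0\ge2$, there are $C,A>0$ with the following property. Let $0<\ell'\le\ell$ and $K\ge4C_0$, and put $Z=K\ell/\ell'$. Let $p_i$ be finitely many points of $\La$, at least $\ell$ apart, at which $\La$ is $(10K\ell,b)$-flat. Let $g_i$ be smooth functions supported in $D(p_i,C_0\ell)$, with
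\[
\|g_i\|_{\ell'}\le a,\qquad\int|g_i|\le\de\ell^m,\qquad
\Bigl|\int x^\al g_i\,\d x\Bigr|\le ab\,\ell^{m+|\al|}\ \text{ for }|\al|<\nu.
\]
Suppose $C(a+b)Z^A\le1$. Then we can change $\iota$ within the discs $D(p_i,3K\ell)$ so that the angle becomes $\th-\sum g_i+E$, where
\[
\|E\|_{\ell'}\le C\de K^{-\nu}+Ca(a+b)Z^A.
\]
The change in $\iota/\ell'$ is at most $CaZ^A$ in the $C^{11,1/2}$ norm at scale $\ell'$.
\end{lem}

\begin{proof}
Each disc $D(p_i,4K\ell)$ meets at most $CK^m$ others, so we can divide these discs into $CK^m$ classes of disjoint discs. We treat the classes in turn. When we reach $p_i$, the immersion near $p_i$ is still the graph of some $\na V$ over the original tangent plane. Regard $g_i$ as a function on this plane, using the current projection, and replace $V$ by $V-w_i$, where $w_i=\chi(x/K\ell)\,(\Ga*g_i)$.

Schauder estimates bound $\|\na^2w_i\|_{\ell'}$ by $a$ times a power of $Z$. By induction, the same holds for the total change in $\iota$, and so for the difference between the current and original coordinates. Thus the moments of $g_i$ of order less than $\nu$ remain bounded, relative to $\ell$, by $a(a+b)$ times a power of $Z$.

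We have $\De w_i=g_i+E_i$, where $E_i$ is supported in $K\ell\le|x|\le2K\ell$. Expanding $\Ga(x-y)$ in $y$ to order $\nu-1$ bounds $E_i$ by $C\de K^{-m-\nu}$ plus the contribution of these moments. By \eqref{graph} the angle changes by $-\De w_i$, with an error at most $a(a+b)$ times a power of $Z$. At each point at most $CK^m$ of these errors add up.
\end{proof}

\begin{cor}
\label{bumps}
Given $\nu$, there are $C_0,C,A$ with the following property. Let $\ell'\le\ell/10$ and $K\ge4C_0$, and put $Z=K\ell/\ell'$. Let $\vp$ be a smooth, compactly supported function on $\La$ with $\|\vp\|_\ell\le\de$. Suppose $\La$ is $(20K\ell,b)$-flat within distance $K\ell$ of $\supp\vp$, and $C(\de+b)Z^A\le1$. Then there are points $p_j$ within $2C_0\ell$ of $\supp\vp$ and at least $\ell$ apart, numbers $Q_j$ with $|Q_j|\le C\de\ell^m$, and a change of $\iota$ within distance $4K\ell$ of $\supp\vp$, after which the angle is
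\[
\th-\vp+\sum_jQ_j\be^j+E,\qquad\|E\|_{\ell'}\le C\de K^{-\nu}+C\de(\de+b)Z^A.
\]
Here $\be^j$ is $\be_{\ell'}$ in the coordinates at $p_j$. The change in $\iota/\ell'$ is at most $C\de Z^A$, in the norm of Lemma \ref{move}.
\end{cor}

\begin{proof}
Let $\{p_j\}$ be a maximal $\ell$-separated subset of the $2C_0\ell$-neighbourhood of $\supp\vp$. Let $\chi_i$ be a partition of unity near $\supp\vp$, subordinate to the discs $D(p_i,2\ell)$, with $\|\chi_i\|_\ell\le C$. Fix $i$ with $\chi_i\vp\ne0$. A polynomial $h$ of degree less than $\nu$ on $B_{C_0\ell}$ has $|\na h|\le C\sup|h|/C_0\ell$, with $C$ depending only on $m,\nu$. So for $C_0$ large, $\sup|h|\le2\max_j|\int h\be^j|$, the maximum being over those $\be^j$ supported in $D(p_i,C_0\ell)$.

By duality there are $Q_{ij}$ with $\sum_j|Q_{ij}|\le C\de\ell^m$, such that $g_i=\chi_i\vp-\sum_jQ_{ij}\be^j$ has vanishing moments of order less than $\nu$. Apply Lemma \ref{move} with $a=C\de Z^m$, and put $Q_j=\sum_iQ_{ij}$.
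\end{proof}

\subsection{Replacing two opposite bumps by a neck}

The next lemma is stated at unit scale, for angles near 0. We shall also use it after a dilation, and after multiplying by $e^{i\th_0/m}$, which adds $\th_0$ to all angles.

\begin{lem}
\label{glue}
Given a compact set of Lawlor pairs and $C_1\ge1$, there are $c_0\in(0,\frac1{10})$ and $C>0$ with the following property. Let $(P_+,P_-)$ be one of these pairs. Let $D_\pm$ be the graph of $\na V_\pm$ over $B_4\subset P_\pm$, with $\|\na V_\pm\|_{C^{11,1/2}}\le b$, and with angle within $e$ of $\pm q\be$ in $C^{10,1/2}$. Suppose $0<q\le b\le c_0$ and $e\le C_1q$, and put $\ep=q^{1/m}$. Then the parts of $D_\pm$ over $B_3$ can be replaced by a smooth Lagrangian neck such that, for some point $z_0$:
\begin{itemize}
\item[{\rm(i)}] $\th=0$ where $|z-z_0|\le\frac12$;
\item[{\rm(ii)}] where $|z-z_0|\le\frac14$, the neck is $\bigl(c_0(\ep+|z-z_0|),1\bigr)$-flat;
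\item[{\rm(iii)}] where $|z-z_0|\ge\frac18$, it consists of two graphs over $P_\pm$ of $C^{11,1/2}$ norm at most $Cb$, on which $\|\th\|_{C^{10,1/2}}\le C\bigl(e+(b+\ep)q\bigr)$;
\item[{\rm(iv)}] the volume, and the Gauss measure in the distance $d$, change by at most $C\ep$.
\end{itemize}
\end{lem}

\begin{proof}
The discs meet at one point $z_0=O(b)$, where their angles are at most $e$. Multiply their tangent planes there by unit scalars to make them SL. This gives a nearby Lawlor pair. Take $z_0$ as origin, and rename this pair $P_\pm$, and the potentials of the discs over it $V_\pm$. Put $e_1=C(e+bq)$, so that $e_1\le Cq$. Then the angles are within $e_1$ of $\pm q\be$, and $V_\pm=O(e_1|x|^2+b|x|^3)$, with corresponding bounds on derivatives.

Let $\mathcal N$ be the neck of Theorem \ref{lawlor} dilated by $\ep$. Its ends, where $|x|\ge R\ep$ say, are the graphs of $\na f_\pm$, where now $f_\pm=\pm q\Ga+O(\ep q|x|^{1-m})$. Choose a Lagrangian neighbourhood for the undilated neck in which, on the ends, the graph of $\d v$ is the graph of $\na(f_\pm+v)$ over $P_\pm$, and dilate it. Let $\mathcal F(v)$ be the angle of the graph of $\d v$. Then $\mathcal F(0)=0$ and $D\mathcal F(0)=\De$.

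Put $\rho=\ep+|z|$. Let $\|v\|_{k,\lambda}$ be the supremum over $\mathcal N$ of $\rho^{-\lambda}$ times the local $C^{k,1/2}$ norm of $v$ at scale $\rho$. Take $\lambda=\frac52-m$, which lies in $(2-m,0)$. By \eqref{barrier} with $s=-\lambda/2$, the maximum principle on an exhaustion, and Schauder estimates, $\De$ has a right inverse which is bounded from $\|\cdot\|_{10,\lambda-2}$ to $\|\cdot\|_{12,\lambda}$, uniformly in $\ep$.

Let $v$ be $\chi V_\pm$ on the ends, cut off to zero between $|x|=2R\ep$ and $|x|=R\ep$. Then $\|v\|_{12,2}\le Cb$. Since $F(A+B)=F(A)+F(B)+O(|A||B|)$, where $|x|\le1$ the local norm of $\mathcal F(v)$ is at most
\[
C\bigl(e_1+(e_1+b\rho)q\rho^{-m}\bigr)\le Ce_1\rho^{\lambda-2}.
\]
This includes the region $\rho\le C\ep$, where $q\rho^{-m}$ is comparable with 1. Let $\chi_1$ be a cutoff on $\mathcal N$ which equals 1 except where $|x|\ge\frac34$ on the ends, and vanishes for $|x|\ge1$. We solve
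\[
\mathcal F(v+u)=(1-\chi_1)\mathcal F(v).
\]
The linearization at $v$ differs from $\De$ by $O(b)$ in operator norm. The remainder is Lipschitz in $u$ with constant $C\|u\|_{12,2}$. If $\|u\|_{12,\lambda}\le Ce_1$, then $\|u\|_{12,2}\le Ce_1\ep^{\lambda-2}\le C\ep^{1/2}$. So the contraction principle gives such a solution $u$, and it is smooth by elliptic regularity.

Keep the graph of $\d(v+u)$ up to $|x|=1$, and continue it by the graphs of $\na\bigl(V_\pm+\chi(f_\pm+u)\bigr)$. Then (i) holds. So does (ii), as $\|v+u\|_{12,2}$ is small. Away from the origin, $\De\bigl(\chi(f_\pm+u)\bigr)=\mp q\be+O(e_1+\ep q)$. This cancels the bump, and \eqref{graph} gives (iii). For (iv), the region $\rho\le\ep^{1/2}$ has volume $O(\ep^{m/2})$, and outside it the points and tangent planes move by $O(\ep^{m/2})$.
\end{proof}

\subsection{Sharing the auxiliary planes}

We shall need a second sheet through each bump. Using a new plane for each would add far too much volume. Instead we take many translates of $\La$, and let each auxiliary plane pass through bumps on many of them.

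\begin{lem}
\label{match}
Let $\ka$ be a smooth probability density on $\C^m$ with compact support, and let $z_1,\ldots,z_h\in\C^m$. For each $j$ let $(Y_j,\varpi_j)$ be a finite measure space. Suppose each $y\in Y_j$ has a set of {\rm marks} in $\C^m$, of bounded cardinality and depending measurably on $y$, such that the integral over $Y_j$ of the counting measure of the marks is $\ka(z-z_j)\,\d z$.

Then for any $t>0$ there are $n\ge1$, vectors $a_1,\ldots,a_n\in\supp\ka$, and for each $j$ a list of at most $n\varpi_j(Y_j)$ elements of $Y_j$, with the following property. The marks of these elements can be paired with the points $z_j+a_i$, at distances less than $t$, leaving at most $tn$ marks and points unpaired.
\end{lem}

\begin{proof}
Choose the $a_i$ independently with law $\ka$. Choose $\lfloor n\varpi_j(Y_j)\rfloor$ elements of $Y_j$ independently, with law proportional to $\varpi_j$. In each cube of a fixed grid of diameter less than $t$, the numbers of points and of marks, divided by $n$, have the same limit almost surely.
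\end{proof}

In using the lemma we replace $(\La,N)$ by the union of the translates $\La+a_i$ and some auxiliary sheets, with weight $nN$. We choose $t$ last, so we may give each unpaired point or mark a new sheet of its own, at negligible cost in weighted volume.

\section{Making the angle uniformly small}
\label{s5}

\begin{prop}
\label{stageA}
Given a bounded open set $W$ and $\Th,\tau,\si>0$, there is $C>0$ with the following property. Let $(\La,N)$ have $|\th|\le\Th$ over $W$, and let $B$ be the weighted volume of the set over $W$ where $|\th|>\tau$. Then there is a weighted Lagrangian $(\La',nN)$ with $|\th|\le2\tau$ over $W_\si$. Over $W_\si$, it is obtained from a union of $n$ translates of $\La$, by vectors of length at most $\si$, by removing and adding pieces of weighted volume at most $CB$.
\end{prop}

\begin{proof}
We shall fix a large $K$ depending only on $m$, and then a small $\de\le\tau/10$. Suppose $|\th|\le\Th'$ over $W$, where $2\tau<\Th'\le\Th$. We show how to achieve $|\th|\le\Th'-\de/2$ over $W_{5\si'}$, for any $\si'>0$, using translations of length at most $\si'$ and changing weighted volume at most $CB$. The new value of $B$ is then at most $CB$. Repeating this at most $2\Th/\de+1$ times, with $\si'$ small, proves the proposition.

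Let $\psi:\R\to[-\de,\de]$ be smooth, odd and nondecreasing, with $\psi=0$ on $[0,\Th'-2\de]$ and $\psi=\de$ on $[\Th'-\de,\infty)$. Let $\vp$ be $\psi(\th)$ times a cutoff which equals 1 on $W_{2\si'}$ and is supported in $W_{\si'}$. Then $|\th-\vp|\le\Th'-\de$ over $W_{2\si'}$, and $|\th|>\tau$ on $\supp\vp$.

Apply Corollary \ref{bumps} with $\nu=1$ and $\ell'=\ell/10$, and with $2\de$ in place of $\de$. Take $\ell$ so small that $b\le\de$, that $\th$ and $\vp$ are within $\de^2$ of constants in the norm $\|\cdot\|_\ell$ on each disc involved, and that $\La$ is only changed where $|\th|>\tau$. Put $e=\de K^{-1/2}$ and $q_j=Q_j(\ell')^{-m}$. For $K$ large and $\de$ small we have $\|E\|_{\ell'}\le e/C$, with $C$ as large as we wish.

Call $p_j$ a {\it hole} if it lies over $W_{3\si'}$ and $|q_j|\ge e$. There are at most $CNB\ell^{-m}$ holes. The other bumps over $W_{3\si'}$ contribute at most $Ce$ to the angle. For each hole let $z_j=\iota(p_j)$ and $\th_j=(\th-\vp)(p_j)$, and let $P_j$ be $T_{p_j}\La$ multiplied by a scalar near 1 to have angle $\th_j$. Choose $P_j'$, also with angle $\th_j$, so that $e^{-i\th_j/m}(P_j,P'_j)$ is a standard Lawlor pair. It is taken in this order if $q_j>0$, and in the opposite order otherwise.

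Next we make a sheet with the opposite bump, out of the SL plane $\Pi_j=e^{-i\th_j/m}P'_j$. Use \eqref{radial} with $\ga(s)=se^{i\al(s)}$. Here $\al$ is monotone, equals $\th_j/m$ for $s\le3K\ell'$ and 0 for $s\ge C_2\ell$, and has $|s\al'|\le e$. This is possible with $C_2$ depending only on $m,\Th,\de,K$. The resulting Lagrangian agrees with $P_j'$ near 0 and with $\Pi_j$ outside $B_{C_2\ell}$. Its angle is within $e$ of the interval between 0 and $\th_j$. Replace its central disc by the graph of the gradient of
\[
-Q_j\,\chi(x/K\ell')\,(\Ga*\be_{\ell'}).
\]
There the angle is $\th_j-Q_j\be_{\ell'}+O(\de K^{-m}+\de^2)$, and the error is $O(\de^2)$ on $B_{4\ell'}$. Call this local modification of $\Pi_j$ a {\it twist}.

Let $\ka$ be a smooth probability density supported in the ball of radius $\si'$, and put $L=3C_2\ell$. Let $Y_j$ consist of the planes $z_j+y+\Pi_j$, for $y\in J\Pi_j$ with $|y|<\si'$, with the measure $L^m(\sup\ka)\,\d y$, marked at random as follows. Take a uniformly shifted cubical lattice of spacing $L$ in the plane, and mark each lattice point $z$ with probability $\ka(z-z_j)/\sup\ka$. The hypothesis of Lemma \ref{match} holds, and $\varpi_j(Y_j)\le C\ell^m$.

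Apply that lemma, and put a twist at each paired mark. Give each unpaired hole its own plane with one twist. The weighted volume of all these sheets over $W$ is at most $CB$. Now Lemma \ref{glue} applies at scale $\ell'$ at every hole of every translate, with $q=|q_j|$ and with $b$ at most $\de$ times a constant depending on $K$. It leaves an angle within $Ce+o(\de)$ of $\th_j$, as $\de\to0$ with $K$ fixed. So over $W_{5\si'}$ we have $|\th|\le\Th'-\de+C\de K^{-1/2}+o(\de)$, where $C$ depends only on $m$. This is at most $\Th'-\de/2$ for $K$ large and $\de$ small.
\end{proof}

\section{Making the angle small compared with the curvature}
\label{s6}

The necks we attach from now on are much smaller than the distances between them. It is important that they are exactly SL, so that later steps never have to work at the scale of an earlier neck.

\begin{dfn}
\label{adm}
Let $c_0$ be the constant of Lemma \ref{glue} for the standard pairs. A {\it core} at scale $r$, with {\it centre} $z_0$ and {\it size} $\ep$, is a compact domain $X\subset\La$ such that $|\iota-z_0|\ge r/c_0$ on $\partial X$, that $\th=0$ within distance $r$ of $X$, and that $\La$ is $(\varrho(p),1)$-flat at each $p\in X$, where
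\[
\varrho(p)=\min\bigl\{r,\,c_0(\ep+|\iota(p)-z_0|)\bigr\}.
\]
We call $\La$ {\it $(r,b,\de)$-admissible} over $W$ if it has a finite family of disjoint cores at scale $r$, and at every other point over $W$ it is $(r,b)$-flat with $\|\th\|_r\le\de$.
\end{dfn}

\begin{prop}
\label{stageB}
There are $A,C,K_*$, depending only on $m$ and an upper bound for the diameter of $W$, with the following property. Let $K\ge K_*$, and suppose $r,b\le K^{-A}$ and $\de\le bK^{-A}$. Let $(\La,N)$ be $(r,b,\de)$-admissible over $W$, with cores of size at least $\de^{1/m}r$, and with weighted volume at most $M$ over $W$. Put
\[
\si=K^{-2},\qquad r'=rK^{-9},\qquad b'=b/2,\qquad\de'=\de K^{-119}.
\]
Then there is $(\La',N')$ which is $(r',b',\de')$-admissible over $W_{5\si}$, with cores of size at least $(\de')^{1/m}r'$. Its weighted volume over $W_{5\si}$ is at most $M(1+C\si)$, and $d_{W_{5\si}}(|\La'|/N',|\La|/N)\le CM\si$.
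\end{prop}

\begin{proof}
Write $K^*$ for a power of $K$ whose exponent depends only on $m$, and not on $A$. Call a quantity {\it negligible} if it is at most $\de K^*(r+b+\de^{1/m})$. For $A$ large, negligible quantities are at most $\de K^{-120}$. Put
\[
\ell=rK^{-2},\qquad L=\ell K^{-5},\qquad\ell'=L/10,\qquad e=\de K^{-119-1/2}.
\]

{\it Step 1: bumps on $\La$.} Let $\vp$ be $\th$ times a cutoff at scale $\si$, which equals 1 on $W_{2\si}$ and is supported in $W_\si$. Apply Corollary \ref{bumps} with $\nu=120$. This changes nothing within distance $r/2$ of the cores. Over $W_{3\si}$ the angle becomes $\sum Q_j\be^j+E$, with $\|E\|_{\ell'}\le C\de K^{-120}$. Put $q_j=Q_j(\ell')^{-m}$, so that $|q_j|\le\de K^*$.

Call $p_j$ a {\it hole} if it lies over $W_{3\si}$ and $|q_j|\ge e$. There are at most $CNM\ell^{-m}$ holes. For each hole let $z_j=\iota(p_j)$, and let $P_j$ be $T_{p_j}\La$ multiplied by a scalar near 1 to be SL. Let $P_j'$ complete it to a standard pair, in the order given by the sign of $q_j$.

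{\it Step 2: the auxiliary sheets.} Let $\ka$ be a fixed smooth radial probability density rescaled to have support in the ball of radius $\si$. Fix a hole, and write points of $\C^m$ as $z_j+x+Jy$ with $x,y\in P'_j$. Define functions on $P_j'$ by
\[
f_y(x)=-Q_j\ell^{-m}\ka(x,y),\qquad u_y=\Ga*f_y.
\]
These, and their derivatives in $x$ and $y$ up to order 20, are bounded by $\de K^*$. For $|y|<2\si$, let $H_y$ be the graph of $y+\na u_y$ over $P_j'$. Its angle is $f_y$ up to a negligible error. The map $\Psi(x,y)=(x,y+\na u_y(x))$ is a diffeomorphism close to the identity. Define
\[
\lambda_y(x)=\ell^{-m}\,\ka\bigl(\Psi(x,y)\bigr)\det D\Psi(x,y).
\]
Then $f_y+Q_j\lambda_y$ is negligible, and $0\le L^m\lambda_y\le CK^{4m-5m}\le1$.

We mark points of $H_y$ by systematic sampling \cite{Mado}. Take a uniformly shifted cubical lattice of spacing $L$ in $P_j'$, and put $\pi_x=L^m\lambda_y(x)$ at each lattice point $x$. Write $x^-,x^+$ for the neighbours of $x$ in the first coordinate direction. Let $S_x$ be the sum of $\pi$ over the row of $x$ in this direction, up to and including $x$. Choose $t$ uniformly in $[0,1)$, and mark the point of $H_y$ over $x$ if $\lfloor S_x+t\rfloor>\lfloor S_{x^-}+t\rfloor$. This happens with probability $\pi_x$. If $I_x\in\{0,1\}$ indicates whether $x$ is marked, then
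\begin{equation}
\label{tele}
I_x-\pi_x=R_x-R_{x^-},\qquad\text{where }R_x=\lfloor S_x+t\rfloor-S_x\in[-1,1].
\end{equation}

Let $Y_j$ be the set of these marked sheets, with measure $\ell^m\d y$ times the law of the marking. By the choice of $\lambda_y$, its marks have density exactly $\ka(z-z_j)$. Also $\varpi_j(Y_j)\le C\ell^m\si^m$.

{\it Step 3: bumps on the auxiliary sheets.} Let $\xi^x$ be the translates to the lattice points of a fixed smooth bump at scale $L$, with $\int\xi^x=1$ and $\sum\xi^x=L^{-m}$. Let $\be^x$ be $\be_{\ell'}$ centred at $x$. As $\lambda_y$ varies on the scale $\si$, and $L\le r$, the angle of $H_y$ is $-Q_j\sum\pi_x\xi^x$ up to a negligible error. By \eqref{tele}, this sum equals
\[
-Q_j\sum I_x\be^x+\sum g_x,\qquad\text{where}\quad
g_x=-Q_j\pi_x(\xi^x-\be^x)+Q_jR_x(\be^x-\be^{x^+}).
\]
Each $g_x$ has integral zero, and $\int|g_x|\le C\de K^{5m}L^m$.

Apply Lemma \ref{move} to the $g_x$ in a ball much larger than $W$, with $\nu=1$, with $L$ in place of $\ell$, and with $K^{120+5m}$ in place of $K$. The hypotheses hold for $A$ large, because $H_y$ is $(\si,\de K^*)$-flat. Afterwards the angle of $H_y$ over $W$ is $-Q_j\sum I_x\be^x$, with an error at most $C\de K^{-120}$ in $\|\cdot\|_{\ell'}$. The marks have moved by at most $\de K^*\ell'$.

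{\it Step 4: gluing.} Apply Lemma \ref{match}, with $t$ very small. Give each unpaired hole its own sheet, the graph of $-Q_j\na(\Ga*\be_{\ell'})$ over a translate of $P'_j$. Give each unpaired mark the graph of $Q_j\na(\Ga*\be_{\ell'})$ over a translate of $P_j$. Up to negligible errors, the angle of each such sheet is the required single bump.

Now every hole and every mark belongs to a pair of discs of radius $4\ell'$ with opposite bumps. These discs are disjoint as subsets of the immersed manifold. At scale $\ell'$, each pair satisfies the hypotheses of Lemma \ref{glue}, with the present $e$, with $q=|q_j|\ge e$, and with $b$ replaced by $CbK^{-7}+\de K^*$. Glue them all, to obtain $\La'$.

As cores of $\La'$ we take the translates of the old cores, and the parts of the new necks within $\ell'/4$ of their centres. The new cores have size $|q_j|^{1/m}\ell'\ge e^{1/m}\ell'\ge(\de')^{1/m}r'$. Outside the cores and over $W_{5\si}$, the angle is at most $Ce\le\de'$ in $\|\cdot\|_{r'}$. This includes the bumps that were too small to be holes. There $\La'$ is also $(r',CbK^{-7}+\de K^*)$-flat, and so $(r',b')$-flat. Hence $\La'$ is admissible.

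The auxiliary sheets have weighted volume at most $CM\ell^{-m}\cdot\ell^m\si^m$ over $W$. The translations change the weighted Gauss measure by at most $CM\si$ in $d_{W_{5\si}}$. The deformations and necks change it, and the weighted volume, by at most $M\de^{1/m}K^*$. This proves the last two claims.
\end{proof}

\section{Solving the special Lagrangian equation}
\label{s7}

\subsection{An Implicit Function Theorem}

The constants in the next result do not depend on the volume or the topology of $\La$. Only the part of $\La$ over $W$ is used. Extend $\varrho$ to be $r$ outside the cores.

\begin{prop}
\label{newton}
Given $W$, $s>0$ and $c_0$, there are $c,C>0$ with the following property. Let $\La$ be $(r,1,\de)$-admissible over $W$, with cores of size at least $\ep$, where $\ep\le r\le c$ and $\de\le c\ep^2r^2$. Then $\La$ can be deformed to be SL over $W_s$. Each point moves by at most $C\de\ep^{-2}\varrho$, and each tangent plane by at most $C\de\ep^{-2}$.
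\end{prop}

\begin{proof}
The function $\varrho$ is $c_0$-Lipschitz, and $\La$ is $(\varrho,1)$-flat. Correcting the normal exponential map by Moser's method gives a Lagrangian neighbourhood of radius comparable with $\varrho$, whose fibres are orthogonal to $\La$. This construction is local and commutes with dilations, so it has uniform bounds at scale $\varrho$. The graph of $\d u$ has angle $\th+\De u+\mathcal Q(u)$.

Let $\|u\|$ be the supremum of the local $C^{2,1/2}$ norms at scale $\varrho$. Let $\|f\|'$ be the supremum of $\varrho^4$ times the local $C^{0,1/2}$ norms. Both are taken over $W_{s/3}$. When $\|u\|,\|v\|$ are small compared with $\ep^2$ we have
\begin{equation}
\label{quad}
\|\mathcal Q(u)-\mathcal Q(v)\|'\le C(\|u\|+\|v\|)\|u-v\|.
\end{equation}

Choose a compact smooth domain $D\subset\La$ which lies over $W$ and contains the part over $W_{s/6}$. Let $\zeta$ be a cutoff which equals 1 on $W_{2s/3}$ and is supported in $W_{s/2}$. Since $|\na\th|\le C\de/r$, we have $\De|z|^2\ge1$ on $D$. So every component of $D$ has boundary. Let $\mathcal Pf$ be the solution of $\De u=\zeta f$ on $D$ with zero boundary values. The barrier $C-|z|^2$ and interior Schauder estimates give $\|\mathcal P\th\|\le C\de$.

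We claim that $\|\mathcal Pf\|\le C\ep^{-2}r^{-2}\|f\|'$. On a core with centre $z_0$ and size $\ep_0<r/c_0$, let $h$ be $(\ep_0^2+|z-z_0|^2)^{-1/4}$, cut off at scale $r$ to vanish near the boundary of the core. As the core is minimal and $m\ge3$, equation \eqref{barrier} gives
\[
-\De h\ge{\textstyle\frac14}(\ep_0^2+|z-z_0|^2)^{-5/4}-Cr^{-5/2}.
\]
On this core $\varrho^{-4}\le C\ep^{-3/2}(\ep_0^2+|z-z_0|^2)^{-5/4}+r^{-4}$, and outside such cores $\varrho=r$. So for suitable constants, the function
\[
\mathcal B=C\ep^{-3/2}\sum h+C\ep^{-2}r^{-2}(C-|z|^2)
\]
satisfies $-\De\mathcal B\ge\varrho^{-4}$ and $0\le\mathcal B\le C\ep^{-2}r^{-2}$ on $D$. The maximum principle and interior Schauder estimates prove the claim.

By \eqref{quad} and the claim, $u\mapsto-\mathcal P(\th+\mathcal Q(u))$ is a contraction of a ball of radius $C\de$ when $c$ is small. The fixed point gives an immersion which is SL where $\zeta=1$, and smooth there by elliptic regularity. The bounds follow from $\|u\|\le C\de$ and $\varrho\ge c_0\ep$.
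\end{proof}

\subsection{Proof of Theorem \ref{main} for immersions}

Choose open sets $W^0\Subset W'\Subset U$ and $s>0$ with $W\subset W^0_{5s}$, and let $M$ be as in Proposition \ref{stage0}. Let $\eta>0$. We shall approximate $\mu$ to within $O(\eta)$ in $d_W$.

First we choose constants. Put $K_j=(j+1)K_0$, with $K_0$ so large that $\sum_jK_j^{-2}$ is small compared with $s$, $\eta/M$ and 1. Define
\[
b_j=2^{-j}b_0,\qquad r_{j+1}=r_jK_j^{-9},\qquad\de_{j+1}=\de_jK_j^{-119}.
\]
As $K_j$ grows only linearly, we can choose $b_0$ and then $\de_0$ so small that $b_j\le K_j^{-A}$ and $\de_j\le b_jK_j^{-A}$ for all $j$. If $r_0\le b_0$, then also $r_j\le K_j^{-A}$. Put $\tau=\de_0/4$, and let $\si$ be small compared with $s$ and $\eta/M$.

Let $C_*$ be the constant of Proposition \ref{stageA} for the domain $W^0_\si$ and the numbers $8,\tau,\si$. Apply Proposition \ref{stage0} on $W^0$, with $e$ so small that $(1+C_*)e\le\min(\eta,1)$. This gives $\Th$. Apply Proposition \ref{stageA} with the numbers $\Th,4,\si$. By taking $t$ small in Proposition \ref{stage0}(iii), we can make this change a weighted volume less than $e$. Now $|\th|\le8$ over $W^0_\si$, and $|\th|>\tau$ on weighted volume at most $2e$. Apply Proposition \ref{stageA} again, with the numbers $8,\tau,\si$.

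We obtain a weighted Lagrangian within $O(\eta)$ of $\mu$, with bounded weighted volume, and with $|\th|\le\de_0/2$ over $W^0_s$. By compactness it is $(r_0,b_0,\de_0)$-admissible over $W^0_{2s}$, with no cores, for some small $r_0>0$. We have no lower bound for $r_0$, and need none.

Now apply Proposition \ref{stageB} repeatedly, with $K=K_0,K_1,\ldots$. The weighted volumes stay bounded, and the total change in the weighted Gauss measure is $O(\eta)$. After $j$ steps the Lagrangian is $(r_j,b_j,\de_j)$-admissible over $W^0_{3s}$, with cores of size at least $\ep_j=\de_j^{1/m}r_j$. Since $m\ge3$ and $119>12\cdot9$,
\[
\de_j\ep_j^{-2}r_j^{-2}\le(\de_jr_j^{-12})^{1/3}\longrightarrow0\qquad\text{as }j\to\infty.
\]
So for large $j$, Proposition \ref{newton} makes it SL over $W^0_{4s}$, with an arbitrarily small further change in the weighted Gauss measure. Its part over $W$ is the SL $m$-fold required. \qed

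\subsection{Embedded 3-folds}

Let $m=3$. Applying the above on a larger domain, we have a compact immersed SL 3-fold $L$ whose boundary lies away from $\overline W$. Each component has boundary, as $L$ is minimal. It is enough to approximate $L$, near $\overline W$, by embedded SL 3-folds.

By the Implicit Function Theorem for the Dirichlet problem, each finite-dimensional space of harmonic functions $u$ on $L$ integrates to a family of SL immersions, with first variations $J\na u$. By the Runge approximation theorem of Lax and Malgrange \cite{Lax}, the gradients of harmonic functions can be prescribed at any three distinct interior points. So by compactness and Sard's Theorem, after a small deformation the self-intersections of $L$ near $\overline W$ are finitely many transverse double points.

At each of these the tangent planes form a Lawlor pair. Apply Lemma \ref{glue} there at a fixed small scale, with $e=q\|\be\|_{C^{10,1/2}}$, and let $q\to0$. The result is embedded near $\overline W$. It is admissible, with the constant $c_0$ for these pairs, with $r$ fixed and $\de=O(q)$, and with cores of size comparable with $q^{1/3}$. Thus Proposition \ref{newton} applies for small $q$, and the correction is $O(q^{1/3})$ in $C^1$ at scale $\varrho$.

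Near each former double point the solution is therefore a small graph over a Lawlor neck, in the weighted $C^1$ norm. Elsewhere it is $C^1$-close to an embedding. So it is embedded over $W$, and its Gauss measure tends to $|L|$ as $q\to0$. This completes the proof of Theorem \ref{main}. \qed

\section{Examples and remarks}
\label{s8}

\begin{ex}
Theorem \ref{main} applies to every SL cone in $\C^3$, of any genus, and with immersed or branched link. It also applies to the $\U(1)^{m-2}$-invariant cones of \cite[\S7]{Joyc1} in every dimension, including those with singular links. On any ball, each of these is a limit of nonsingular SL $m$-folds divided by integers.
\end{ex}

\begin{ex}
The multiplicities $N_k$ cannot be omitted. There is an SL cone in $\C^6$ with link $\SU(3)/\SO(3)$. This 5-manifold does not bound, so the cone is not a limit of nonsingular SL 6-folds with multiplicity one; see \cite{HaPa}. Ye \cite{Ye} shows that its products with $\R^k$ also persist among exact SL currents. The theorem shows that such obstructions disappear after division by a large multiplicity.
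\end{ex}

\begin{ex}
Let $\mu$ be the product of Lebesgue measure on $\C^m$ with any probability measure on $\cS$. Then $T_\mu$ has constant coefficients, so $\mu$ is closed. Hence nonsingular SL $m$-folds in a ball can be equidistributed in position, with any prescribed limiting distribution of tangent planes.
\end{ex}

The theorem has three limitations. It is local, as the $L_k$ are only proper in $W$. For $m\ge4$ the $L_k$ may have self-intersections. Finally, the proof gives no bound on $N_k$, and the $L_k$ contain a small proportion of auxiliary sheets which lie far from the support of $\mu$. In particular, it does not decide whether every SL cone in $\C^3$ is a limit of nonsingular SL 3-folds with multiplicity one.

\end{document}
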